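\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\PAut}{PAut}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
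\newtheorem*{rem*}{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Stability for piecewise automorphisms]{Homological stability for piecewise automorphisms of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{homology stability; K-theory of varieties; piecewise isomorphism; Cremona groups.}

\begin{abstract}
The groups of piecewise automorphisms of $n$ disjoint copies of an algebraic variety are shown to satisfy homological stability, in a range that depends neither on the variety nor on the ground field. This identifies their homology in that range with the homology of a K-theory space of varieties, and for rational varieties over infinite perfect fields it gives a description in all degrees. The same method determines which birational self-maps extend to piecewise automorphisms.
\end{abstract}

\maketitle

\section*{Introduction}

Piecewise isomorphisms of algebraic varieties appear in work of Gromov \cite{Gro} and, in connection with the Grothendieck ring of varieties, in work of Larsen and Lunts \cite{LL}. Zakharevich \cite{Z1,Z2} realized this ring as $\pi_0$ of a K-theory spectrum, which is built in the same way as the scissors congruence spectra of polytopes. The basic objects are the following.

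Fix a field $k$. A \emph{variety} is a reduced separated scheme of finite type over $k$. It may be reducible or empty. A \emph{piecewise isomorphism} $X\to Y$ consists of finite partitions $X=\bigsqcup X_j$ and $Y=\bigsqcup Y_j$ into locally closed subvarieties, together with isomorphisms $X_j\to Y_j$. Two of these are identified if they agree on a common refinement. Varieties and piecewise isomorphisms form a groupoid $\cV$, and $\cong$ between varieties will always mean isomorphism in $\cV$. Let $\PAut(X)$ be the automorphism group of $X$ in $\cV$. We write $X+Y$ for the disjoint union and $nX$ for the disjoint union of $n$ copies of $X$. Extension by the identity embeds $\PAut(X)$ into $\PAut(X+Y)$.

For polytopes, Kupers, Lemann, Malkiewich, Miller, and Sroka \cite{KLMMS} proved that the corresponding automorphism groups satisfy homological stability, and deduced that the group of a single polytope has the homology of the K-theory space. Szymik and Wahl \cite{SW} had obtained such a result for the Higman--Thompson groups, and Li \cite{Li} for topological full groups of minimal groupoids with comparison. For varieties the problem has, as far as we know, remained open. In the situations just mentioned, all sufficiently small pieces fit many times into any nonempty object. A variety, in contrast, may contain a given birational type infinitely often, finitely often, or not at all. Moreover, disjoint union of varieties is not cancellative, by a theorem of Borisov \cite{Bo}. Our main result is that stability holds nevertheless, with no hypothesis on the variety or the field.

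\begin{thmA}
Let $A$ and $X$ be varieties over any field. With any constant coefficients, the map
\[ H_i(\PAut(A+nX))\longrightarrow H_i(\PAut(A+(n+1)X)) \]
is surjective for $n\ge 2i$ and bijective for $n\ge 2i+2$.
\end{thmA}

\begin{rem*}
The bound for surjectivity is optimal. For $A=\emptyset$ and $X=\Spec k$ the groups are the symmetric groups, and $H_i(\mathfrak S_{2i-1};\BF_2)\to H_i(\mathfrak S_{2i};\BF_2)$ is not surjective for any $i\ge1$ by Nakaoka's calculation \cite{N}. We make no such claim for the second bound.
\end{rem*}

To describe the homology we need two full subgroupoids of $\cV$. Let $\cV_X$ consist of the varieties $Z$ such that $Z+Z'\cong mX$ for some $Z'$ and $m$. Let $\cV^{<d}$ consist of the varieties of dimension less than $d$. For such a subgroupoid $\cS$, we denote its K-theory space by $\KK(\cS)$, the homotopy groups of this space by $K_i(\cS)$, and its base point component by $\KK(\cS)^\circ$. The spaces $\KK(\cV^{<d})$ form Zakharevich's dimension filtration of the K-theory of varieties. Finally, let $\Cr_d=\Bir(\BA^d)$ be the Cremona group.

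\begin{thmB}\leavevmode
\begin{enumerate}
\item For every variety $X$ and all $n\ge 2i+2$ there is an isomorphism
\[ H_i(\PAut(nX))\cong H_i(\KK(\cV_X)^\circ). \]
In particular, $K_1(\cV_X)$ is the abelianization of $\PAut(4X)$.
\item Let $k$ be infinite and perfect, and let $d\ge1$. There is a homotopy fibration
\[ \KK(\cV^{<d})\longrightarrow E_d\longrightarrow B\Cr_d \]
such that for every irreducible rational variety $X$ of dimension $d$, the space $B\PAut(X)$ maps by a homology isomorphism to a component of $E_d$. Up to isomorphism, $H_*(\PAut(X))$ is the same for all such $X$.
\end{enumerate}
\end{thmB}

\begin{rem*}
Every variety lies in $\cV_{\BA^d}$ for large $d$. So $\KK(\cV)$ is the colimit of the spaces $\KK(\cV_{\BA^d})$, and part (1) accounts for the whole K-theory of varieties. The Cremona groups themselves do not satisfy homological stability with respect to $d$, as Szymik showed in \cite{Sz}.
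\end{rem*}

The proof also bears on two older questions. Larsen and Lunts \cite{LL} asked whether varieties with the same class in $K_0(\cV)$ are piecewise isomorphic. Borisov \cite{Bo} showed that they need not be. Gromov \cite{Gro} asked whether every birational self-map extends to a piecewise automorphism. Lamy and Sebag \cite{LaS} proved this for certain complex threefolds, and Lin and Shinder \cite{LS} found counterexamples, for instance on $\BP^d_{\BC}$ with $d\ge4$. In both cases we obtain a necessary and sufficient condition.

Let $X$ be irreducible of dimension $d$, and let $g\in\Bir(X)$ restrict to an isomorphism $U\to U'$ of dense open subsets. Put
\[ c_X(g)=[X\setminus U']-[X\setminus U]\in K_0(\cV_X\cap\cV^{<d}). \]
We say that $g$ \emph{extends} if it agrees with an element of $\PAut(X)$ on some dense open subset.

\begin{thmC}\leavevmode
\begin{enumerate}
\item Two varieties $X$ and $Y$ are piecewise isomorphic if and only if $Y\in\cV_X$ and $[X]=[Y]$ in $K_0(\cV_X)$.
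\item For irreducible $X$, the map $c_X$ is a homomorphism, and $g\in\Bir(X)$ extends if and only if $c_X(g)=0$. In particular, every element of the commutator subgroup of $\Bir(X)$ extends.
\end{enumerate}
\end{thmC}

\begin{rem*}
With values in $K_0(\cV^{<d})$, this invariant and its role as an obstruction are due to Zakharevich \cite{Z2} and to Lin and Shinder \cite{LS}. The point of part (2) is that vanishing is sufficient, without adding anything to $X$. For rational $X$ over an infinite perfect field the two target groups coincide, by Lemma \ref{lem:room}.
\end{rem*}

Theorems A, B, and C are proved in Sections \ref{section:stability}, \ref{section:stable}, and \ref{section:birational}, respectively. In the first section we let $\PAut(A+nX)$ act on a complex of disjoint copies of $X$, as in the framework of Randal-Williams and Wahl \cite{RWW}. Its connectivity comes from finding a new copy that avoids several given ones, a technique used by Patzt and Wu \cite{PW} for multidimensional Houghton groups. They move the new copy out of the way by a translation. A variety need not have any motions, and we use a conditional cancellation law instead. The second section combines stability with Quillen's results on group completion. The third section uses only the cancellation law.

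\section{Homology stability}\label{section:stability}

Two general facts about simplicial complexes will be quoted. As usual, $(-1)$-connected means nonempty, and $j$-connectedness is no condition for $j\le-2$.

\begin{prop}[{\cite[2.5]{GRW}}]\label{prop:full}
Let $L$ be a full subcomplex of a simplicial complex $K$. Suppose that $L\cap\Lk_K\sigma$ is $(j-p-1)$-connected for every $p$-simplex $\sigma$ of $K$ with no vertex in $L$. Then the inclusion $L\to K$ is $j$-connected.
\end{prop}

Let $K^{\mathrm{ord}}$ be the semisimplicial set whose $p$-simplices are the ordered $(p+1)$-tuples of distinct vertices that span a simplex of $K$.

\begin{prop}[{\cite[2.14]{RWW}}]\label{prop:ord}
Suppose that $K$ is $(r-1)$-connected and that the link of every $p$-simplex is $(r-p-2)$-connected. Then $K^{\mathrm{ord}}$ is $(r-1)$-connected.
\end{prop}

We now turn to varieties. By a point we mean a point of the underlying scheme. A piecewise isomorphism induces a bijection on points which preserves residue fields and constructible subsets. A constructible subset of a variety defines an object of $\cV$, namely the disjoint union of the strata of a partition into locally closed subvarieties. Up to canonical isomorphism this object does not depend on the partition. Piecewise isomorphisms can be restricted to constructible subsets, and they can be glued along finite constructible partitions.

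An \emph{embedding} $Z\to X$ is a piecewise isomorphism from $Z$ onto a constructible subset of $X$. Thus $Z\in\cV_X$ if and only if $Z$ embeds into some $mX$. We will use the following standard fact several times. If $\eta$ is the generic point of an irreducible component of $Z$, then every constructible subset of $Z$ containing $\eta$ contains an open neighbourhood of $\eta$ in $Z$.

\begin{prop}\label{prop:cancel}
If $A+Z\cong B+Z$ and $Z\in\cV_A$, then $A\cong B$.
\end{prop}

\begin{proof}
Since $Z$ is noetherian, there is a minimal closed subset $C\subset Z$ with $A+C\cong B+C$. It lies in $\cV_A$, so we may assume that $C=Z$. Suppose that $Z$ is not empty. We will contradict minimality by finding a nonempty open subset $U\subset Z$ such that
\begin{equation}\label{eq:smaller}
A+(Z\setminus U)\cong B+(Z\setminus U).
\end{equation}
Choose a piecewise isomorphism $\phi\colon A+Z\to B+Z$, and let $\eta$ be the generic point of an irreducible component of $Z$. We regard points and subsets of $Z$ as lying in both the source and the target of $\phi$.

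Assume first that $\phi(\eta)\ne\eta$. Choose a constructible subset $D\subset B+Z$ that contains $\eta$ but not $\phi(\eta)$. The set of all $z\in Z$ with $z\in D$ and $\phi(z)\notin D$ is constructible and contains $\eta$. Hence it contains an open neighbourhood $U$ of $\eta$. The subsets $U$ and $\phi(U)$ of $B+Z$ are disjoint. Let $\tau\in\PAut(B+Z)$ be given by $\phi$ on $U$, by $\phi^{-1}$ on $\phi(U)$, and by the identity elsewhere. Then $\tau\phi$ maps $U$ onto $U$. Its restriction to the complement of $U$ gives \eqref{eq:smaller}.

Now assume that $\phi(\eta)=\eta$. In the partitions defining $\phi$, the two strata containing $\eta$ both contain an open neighbourhood of $\eta$ in $Z$. So $\phi$ restricts to an isomorphism $U'\to U$ between open neighbourhoods of $\eta$ in $Z$. An embedding $Z\to mA$ sends some open neighbourhood of $\eta$ into a single copy of $A$. After shrinking $U$ and $U'$, we may therefore assume that $U$ embeds into $A$. Write $A\cong A_0+U\cong A_0+U'$. Then
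\[ A+(Z\setminus U)\;\cong\; A_0+Z\;\cong\; A+(Z\setminus U')\;\cong\; B+(Z\setminus U), \]
where the last isomorphism is the restriction of $\phi$. This is again \eqref{eq:smaller}.
\end{proof}

\begin{rem}
In the terminology of \cite{AGOP}, the proposition says that the monoid of isomorphism classes of $\cV$ is strongly separative. The hypothesis $Z\in\cV_A$ was needed only in the second case. There $\phi$ induces a birational self-map of a component of $Z$, and $Z\setminus U$ need not be piecewise isomorphic to $Z\setminus U'$.
\end{rem}

For the rest of this section fix $A$ and $X$. We may assume that $X$ is nonempty. Put $Y_n=A+nX$ and $G_n=\PAut(Y_n)$, and let $e_j$ be the inclusion of the $j$-th copy of $X$.

\begin{defn}
Let $S_n$ be the simplicial complex whose vertices are the embeddings $X\to Y_n$, and whose simplices are the finite nonempty sets of embeddings with pairwise disjoint images.
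\end{defn}

This is a flag complex, on which $G_n$ acts by composition. For $0\le p\le n$ let
\[ \sigma_p=(e_{n-p+1},\dots,e_{n+1}). \]
This is a $p$-simplex of $S_{n+1}^{\mathrm{ord}}$, and its stabilizer in $G_{n+1}$ is $G_{n-p}$.

\begin{lem}\label{lem:copies}\leavevmode
\begin{enumerate}
\item For $p\le n-1$, the group $G_{n+1}$ acts transitively on the $p$-simplices of $S_{n+1}^{\mathrm{ord}}$.
\item Every set of at most $n$ vertices of $S_{n+1}$ has a common neighbour.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $(f_0,\dots,f_p)$ be a simplex, and let $C\subset Y_{n+1}$ be the complement of the images of the $f_j$. Then
\[ Y_{n-p}+(p+1)X\cong C+(p+1)X. \]
Since $n-p\ge1$, Proposition \ref{prop:cancel} gives a piecewise isomorphism $Y_{n-p}\to C$. Gluing it to $f_0,\dots,f_p$, we get an element of $G_{n+1}$ that takes $\sigma_p$ to the given simplex.

For (2), let $f_1,\dots,f_m$ be vertices with $m\le n$. Their images may overlap. Let $D$ be the union of the images, and let $C$ be the complement of $D$. The sets $f_j(X)\setminus\bigcup_{l<j}f_l(X)$ form a constructible partition of $D$, and each of them embeds into $X$. Hence $D+D'\cong nX$ for some $D'$, and
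\[ (A+X+D')+D\cong Y_{n+1}\cong C+D. \]
As $D\in\cV_X$, Proposition \ref{prop:cancel} gives $C\cong A+X+D'$. So there is an embedding $X\to C$, and it is adjacent to every $f_j$.
\end{proof}

The second part of the lemma implies high connectivity by a general property of flag complexes. This property is known (cf.\ \cite{Me,Ka}), and we include the short proof. The empty set of vertices is understood to have a common neighbour exactly when the complex is nonempty.

\begin{lem}\label{lem:flag}
Let $m\ge0$, and let $K$ be a flag complex in which every set of at most $m$ vertices has a common neighbour. Then $K$ is $j$-connected whenever $2j+2\le m$.
\end{lem}

\begin{proof}
We use induction on $j$, the case $j\le-1$ being clear. Let $j\ge0$ and choose a vertex $v$. Let $L$ be the full subcomplex on $v$ and its neighbours. It is a cone, because $K$ is flag.

Let $\sigma$ be a $p$-simplex with no vertex in $L$. Then $L\cap\Lk_K\sigma$ is the full subcomplex on the common neighbours of $v$ and the vertices of $\sigma$. We claim that it is $(j-p-1)$-connected. There is nothing to show for $p>j$. For $p\le j$ we have
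\[ 0\le 2(j-p-1)+2\le m-p-2. \]
In the flag complex $L\cap\Lk_K\sigma$, every set of at most $m-p-2$ vertices has a common neighbour. So the claim follows by induction. By Proposition \ref{prop:full} the inclusion $L\to K$ is $j$-connected, and hence $K$ is $j$-connected.
\end{proof}

\begin{cor}\label{cor:conn}
The semisimplicial set $S_{n+1}^{\mathrm{ord}}$ is $(\lfloor n/2\rfloor-1)$-connected.
\end{cor}

\begin{proof}
Put $r=\lfloor n/2\rfloor$. By Lemmas \ref{lem:copies} and \ref{lem:flag}, the complex $S_{n+1}$ is $(r-1)$-connected. For $p\le r-1$, the link of a $p$-simplex is a flag complex in which every set of at most $n-p-1$ vertices has a common neighbour. Since $2(r-p-2)+2\le n-p-1$, this link is $(r-p-2)$-connected. Proposition \ref{prop:ord} now applies.
\end{proof}

It remains to run Quillen's spectral sequence argument. We give the details, because $\cV$ is not cancellative and we have transitivity only in a range.

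\begin{proof}[Proof of Theorem A]
Write $s$ for the stabilization maps. Let $\tilde C_*$ be the augmented chain complex of $S_{n+1}^{\mathrm{ord}}$ with the given coefficients. There is a spectral sequence (cf.\ \cite[Chapter VII]{Br}) with
\[ E^1_{p,q}=H_q(G_{n+1};\tilde C_p),\qquad p\ge-1, \]
and $E^\infty_{p,q}=0$ for $p+q\le\lfloor n/2\rfloor-1$ by Corollary \ref{cor:conn}.

We have $E^1_{-1,q}=H_q(G_{n+1})$. For $0\le p\le n$, Shapiro's lemma shows that the orbit of $\sigma_p$ contributes a summand $H_q(G_{n-p})$ to $E^1_{p,q}$. By Lemma \ref{lem:copies}, this summand is all of $E^1_{p,q}$ if $p\le n-1$. For $p\ge1$, each face of $\sigma_p$ is carried to $\sigma_{p-1}$ by a permutation of the last $p+1$ copies of $X$, and such a permutation commutes with $G_{n-p}$. So every face map induces $s$ on this summand, as does the augmentation for $p=0$. Therefore $d^1$ restricted to $H_q(G_{n-p})$ equals $s$ for even $p$ and is zero for odd $p$.

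We prove the theorem by induction on $i$. It is trivial for $i=0$, so let $i\ge1$. We claim that
\begin{equation}\label{eq:E2}
E^2_{p,q}=0\qquad\text{if } p\ge1,\ q<i,\text{ and } 2(p+q)\le n.
\end{equation}
These conditions imply $p\le n-1$. If $p$ is odd, then $n-p-1\ge2q$. So $s\colon H_q(G_{n-p-1})\to H_q(G_{n-p})$ is surjective by induction, and the differential into $E^1_{p,q}$ is surjective. If $p$ is even, then $n-p\ge2q+2$. So the differential $s\colon H_q(G_{n-p})\to H_q(G_{n-p+1})$ out of $E^1_{p,q}$ is injective by induction. This proves \eqref{eq:E2}.

Let $n\ge2i$. The cokernel of $s\colon H_i(G_n)\to H_i(G_{n+1})$ is $E^2_{-1,i}$. For $r\ge2$, the differential into $E^r_{-1,i}$ comes from $E^r_{r-1,i-r+1}$, which vanishes by \eqref{eq:E2}. Hence $E^2_{-1,i}=E^\infty_{-1,i}=0$.

Let $n\ge2i+2$. The differential $E^1_{1,i}\to E^1_{0,i}$ is zero, so the kernel of $s$ is $E^2_{0,i}$. For $r\ge2$, the differential into $E^r_{0,i}$ comes from $E^r_{r,i-r+1}$, which vanishes by \eqref{eq:E2}, and the differential out of $E^r_{0,i}$ has target zero. Hence $E^2_{0,i}=E^\infty_{0,i}=0$.
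\end{proof}

\section{Stable homology}\label{section:stable}

We first recall Quillen's construction of K-theory from \cite{Gra}. Let $(\cS,+)$ be a symmetric monoidal groupoid that acts on a groupoid $\cR$. The category $\langle\cS,\cR\rangle$ has the same objects as $\cR$. A morphism $X\to Y$ is a pair consisting of an object $Z\in\cS$ and an isomorphism $Z+X\to Y$, up to isomorphisms of $Z$. Put $\cS^{-1}\cR=\langle\cS,\cS\times\cR\rangle$, where $\cS$ acts diagonally. The K-theory space of $\cS$ is $\KK(\cS)=B(\cS^{-1}\cS)$, and $K_0(\cS)$ is the Grothendieck group of the monoid $\pi_0\cS$.

\begin{thm}[{Quillen, \cite[pp.~220--223]{Gra}}]\label{thm:quillen}
Suppose that $\Aut(Z)\to\Aut(Z+X)$ is injective for all $Z\in\cS$ and all objects $X$ of $\cS$ or $\cR$.
\begin{enumerate}
\item The functor $\cR\to\cS^{-1}\cR$ induces an isomorphism
\[ (\pi_0\cS)^{-1}H_*(B\cR)\longrightarrow H_*(B(\cS^{-1}\cR)). \]
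\item For every base point in $\cR$, projection to the second factor gives a homotopy fibration
\[ \KK(\cS)\longrightarrow B(\cS^{-1}\cR)\longrightarrow B\langle\cS,\cR\rangle. \]
\end{enumerate}
\end{thm}

We will apply this to full subgroupoids of $\cV$, for which the injectivity hypothesis is clear.

\begin{rem}
For $\cS$ equal to $\cV$, $\cV_X$, or $\cV^{<d}$, the space $\KK(\cS)$ is the infinite loop space of Zakharevich's spectrum (cf.\ \cite{KLMMS}). Indeed, her spectrum is that of the symmetric monoidal category whose objects are finite tuples of nonempty varieties in $\cS$, and whose morphisms are finite partitions into locally closed subvarieties. Disjoint union defines a faithful symmetric monoidal functor from this category to $\cS$. Any two partitions have a common refinement, so the comma categories of this functor are cofiltered. Hence it is a homotopy equivalence by \cite[Theorem A]{Q}.
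\end{rem}

\begin{proof}[Proof of Theorem B(1)]
Apply Theorem \ref{thm:quillen}(1) with $\cS=\cR=\cV_X$. Every object of $\cV_X$ is a summand of some $mX$, so inverting $\pi_0\cV_X$ is the same as inverting $[X]$. Thus $H_i(\KK(\cV_X)^\circ)$ is the colimit over $n$ of the groups $\bigoplus_Y H_i(\PAut(Y))$, where $Y$ runs through the isomorphism classes with $[Y]=n[X]$ in $K_0(\cV_X)$. Each such $Y$ satisfies $Y+mX\cong(n+m)X$ for some $m$. Therefore
\[ H_i(\KK(\cV_X)^\circ)\cong\colim_n H_i(\PAut(nX)), \]
and Theorem A gives the first assertion. The second is the case $i=1$, because the fundamental group of the H-space $\KK(\cV_X)^\circ$ is abelian.
\end{proof}

From now until the end of the section, $k$ is infinite and perfect and $d\ge1$. Let $\cS=\cV^{<d}$. Let $\cR\subset\cV$ be the full subgroupoid of those $d$-dimensional varieties $X$ that have exactly one irreducible component of dimension $d$, this component being rational. Denote its generic point by $\eta_X$. It is the only point of $X$ whose residue field $\kappa(\eta_X)$ has transcendence degree $d$. The groupoid $\cS$ acts on $\cR$ by disjoint union.

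\begin{lem}\label{lem:room}
Every $Z\in\cS$ embeds into every $X\in\cR$.
\end{lem}

\begin{proof}
It suffices to embed $Z$ into an arbitrary nonempty open subset $U\subset\BA^d$. By noetherian induction we may assume that $Z$ is nonempty, and that every proper closed subset of $Z$ embeds into every nonempty open subset of $\BA^d$.

Let $\eta$ be the generic point of a component of $Z$. Since $k$ is perfect, $\kappa(\eta)$ is a finite separable extension of a purely transcendental extension of $k$ of transcendence degree at most $d-1$. By the primitive element theorem, $\kappa(\eta)=k(x_1,\dots,x_d)$ for suitable elements $x_j$. Choose a nonzero polynomial $f$ over $k$ that vanishes on $\BA^d\setminus U$. Then $f(x_1+t_1,\dots,x_d+t_d)$ is a nonzero polynomial in $t_1,\dots,t_d$ over $\kappa(\eta)$. As $k$ is infinite, it is nonzero at some $a\in k^d$. So $x+a$ defines a point of $U$ with residue field $\kappa(\eta)$.

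Let $C$ be the closure of this point in $U$. It is birational to the chosen component of $Z$, so some open neighbourhood $O$ of $\eta$ embeds into $C$. Since $\dim C<d$, the open set $U\setminus C$ is nonempty. By induction $Z\setminus O$ embeds into it.
\end{proof}

\begin{cor}\label{cor:alldegrees}
For $X\in\cR$ and $Z\in\cS$, the map $H_*(\PAut(X))\to H_*(\PAut(X+Z))$ is an isomorphism in all degrees.
\end{cor}

\begin{proof}
Fix $i$ and let $n=2i+2$. Applying Lemma \ref{lem:room} to $nZ$, we can write $X\cong A+nZ$. In degree $i$ the map is then bijective by Theorem A.
\end{proof}

\begin{lem}\label{lem:base}
There is a homotopy equivalence $B\langle\cS,\cR\rangle\simeq B\Cr_d$.
\end{lem}

\begin{proof}
An embedding $X\to Y$ between objects of $\cR$ sends $\eta_X$ to $\eta_Y$, so the complement of its image lies in $\cS$. Hence the morphisms of $\langle\cS,\cR\rangle$ are exactly the embeddings. Let $\cB$ be the groupoid with the same objects whose morphisms $X\to Y$ are the $k$-isomorphisms $\Spec\kappa(\eta_X)\to\Spec\kappa(\eta_Y)$. It is connected, and its automorphism groups are isomorphic to $\Cr_d$. Restriction to the distinguished generic points is a functor $\langle\cS,\cR\rangle\to\cB$. By \cite[Theorem A]{Q}, it is enough to show that its comma categories are cofiltered.

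An object of the comma category over $Y$ is a pair $(X,\alpha)$ with $\alpha\colon X\to Y$ in $\cB$. This category is nonempty. Given two objects $(X,\alpha)$ and $(X',\alpha')$, the morphism $(\alpha')^{-1}\alpha$ is induced by an isomorphism from an open neighbourhood $U$ of $\eta_X$ onto an open neighbourhood of $\eta_{X'}$. So $(U,\alpha)$ maps to both objects. Two morphisms $(X,\alpha)\to(X',\alpha')$ agree on $\Spec\kappa(\eta_X)$, and therefore on an open neighbourhood of $\eta_X$. The inclusion of this neighbourhood equalizes them.
\end{proof}

\begin{proof}[Proof of Theorem B(2)]
Put $E_d=B(\cS^{-1}\cR)$. Theorem \ref{thm:quillen}(2) and Lemma \ref{lem:base} give the homotopy fibration.

Let $X\in\cR$, and let $E_X$ be the component of $E_d$ that receives $B\PAut(X)$. By Theorem \ref{thm:quillen}(1), the group $H_*(E_X)$ is generated by fractions $u/[Z]$, where $Z\in\cS$ and $u\in H_*(\PAut(Y))$ for an object $Y\in\cR$ with $Y+T\cong X+Z+T$ for some $T\in\cS$. By Corollary \ref{cor:alldegrees}, we have $[T]\,u=[Z+T]\,v$ for some $v\in H_*(\PAut(X))$. So $u/[Z]$ is the image of $v$, and $H_*(\PAut(X))\to H_*(E_X)$ is surjective. An element of its kernel is annihilated by some $[Z]\in\pi_0\cS$, and hence is zero by the same corollary.

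Finally, two irreducible rational varieties of dimension $d$ can be written as $U+Z$ and $U+Z'$, with $U$ a common dense open subset and $Z,Z'\in\cS$. By Corollary \ref{cor:alldegrees}, both of their groups have the homology of $\PAut(U)$.
\end{proof}

\section{Birational maps}\label{section:birational}

In this section $k$ is again an arbitrary field. Both parts of Theorem C will follow from Proposition \ref{prop:cancel}.

\begin{proof}[Proof of Theorem C(1)]
The condition is clearly necessary. If it holds, then $X+Z\cong Y+Z$ for some $Z\in\cV_X$. Proposition \ref{prop:cancel} gives $X\cong Y$.
\end{proof}

Let $X$ be irreducible of dimension $d$. Suppose that $g\in\Bir(X)$ restricts to an isomorphism $U\to g(U)$ of dense open subsets. If $U_1\subset U$ is a smaller dense open subset and $T=U\setminus U_1$, then
\begin{equation}\label{eq:shrink}
X\setminus U_1\cong(X\setminus U)+T
\qquad\text{and}\qquad
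X\setminus g(U_1)\cong(X\setminus g(U))+T.
\end{equation}
So $c_X(g)$ does not depend on the choice of $U$.

\begin{proof}[Proof of Theorem C(2)]
Given $g,h\in\Bir(X)$, choose $U$ so small that $g$ is an open immersion on $U$ and $h$ is an open immersion on $g(U)$. Then
\[ c_X(hg)=[X\setminus hg(U)]-[X\setminus g(U)]+[X\setminus g(U)]-[X\setminus U]=c_X(h)+c_X(g). \]
Thus $c_X$ is a homomorphism. Its target is abelian, so it vanishes on the commutator subgroup.

If $g$ agrees with $\phi\in\PAut(X)$ on a sufficiently small dense open subset $U$, then $\phi$ restricts to a piecewise isomorphism $X\setminus U\to X\setminus g(U)$. Hence $c_X(g)=0$.

Conversely, let $c_X(g)=0$. Then there is a variety $Z\in\cV_X$ with $\dim Z<d$ such that
\[ (X\setminus U)+Z\cong(X\setminus g(U))+Z. \]
Choose an embedding $Z\to mX$. Let $C\subset X$ be the closure of the image of $Z$ under the composite with the projection $mX\to X$. Then $\dim C<d$, and $Z$ embeds into $mC$. So $U_1=U\setminus C$ is a dense open subset of $X$, and $Z\in\cV_{X\setminus U_1}$. By \eqref{eq:shrink} we have
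\[ (X\setminus U_1)+Z\cong(X\setminus g(U_1))+Z. \]
Proposition \ref{prop:cancel} now gives a piecewise isomorphism $X\setminus U_1\to X\setminus g(U_1)$. Together with $g|_{U_1}$, it forms an element of $\PAut(X)$ that extends $g$.
\end{proof}

\begin{thebibliography}{KLMMS}

\bibitem[AGOP]{AGOP} P. Ara, K. R. Goodearl, K. C. O'Meara, and E. Pardo, \emph{Separative cancellation for projective modules over exchange rings}, Israel J. Math. \textbf{105} (1998), 105--137.

\bibitem[Bo]{Bo} L. Borisov, \emph{The class of the affine line is a zero divisor in the Grothendieck ring}, J. Algebraic Geom. \textbf{27} (2018), 203--209.

\bibitem[Br]{Br} K. S. Brown, \emph{Cohomology of groups}, Graduate Texts in Mathematics, vol.~87, Springer, 1982.

\bibitem[GRW]{GRW} S. Galatius and O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. I}, J. Amer. Math. Soc. \textbf{31} (2018), 215--264.

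\bibitem[Gra]{Gra} D. Grayson, \emph{Higher algebraic K-theory: II (after Daniel Quillen)}, Lecture Notes in Math., vol.~551, Springer, 1976, pp.~217--240.

\bibitem[Gro]{Gro} M. Gromov, \emph{Endomorphisms of symbolic algebraic varieties}, J. Eur. Math. Soc. \textbf{1} (1999), 109--197.

\bibitem[Ka]{Ka} M. Kahle, \emph{Topology of random clique complexes}, Discrete Math. \textbf{309} (2009), 1658--1671.

\bibitem[KLMMS]{KLMMS} A. Kupers, E. Lemann, C. Malkiewich, J. Miller, and R. J. Sroka, \emph{Scissors automorphism groups I: Homological stability and K-theory}, arXiv:2408.08081.

\bibitem[LaS]{LaS} S. Lamy and J. Sebag, \emph{Birational self-maps and piecewise algebraic geometry}, J. Math. Sci. Univ. Tokyo \textbf{19} (2012), 325--357.

\bibitem[LL]{LL} M. Larsen and V. A. Lunts, \emph{Motivic measures and stable birational geometry}, Mosc. Math. J. \textbf{3} (2003), 85--95.

\bibitem[Li]{Li} X. Li, \emph{Ample groupoids, topological full groups, algebraic K-theory spectra and infinite loop spaces}, Forum Math. Pi \textbf{13} (2025).

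\bibitem[LS]{LS} H.-Y. Lin and E. Shinder, \emph{Motivic invariants of birational maps}, Ann. of Math. (2) \textbf{199} (2024), 445--478.

\bibitem[Me]{Me} R. Meshulam, \emph{The clique complex and hypergraph matching}, Combinatorica \textbf{21} (2001), 89--94.

\bibitem[N]{N} M. Nakaoka, \emph{Homology of the infinite symmetric group}, Ann. of Math. (2) \textbf{73} (1961), 229--257.

\bibitem[PW]{PW} P. Patzt and X. Wu, \emph{Stability results for Houghton groups}, Algebr. Geom. Topol. \textbf{16} (2016), 2365--2377.

\bibitem[Q]{Q} D. Quillen, \emph{Higher algebraic K-theory: I}, Lecture Notes in Math., vol.~341, Springer, 1973, pp.~85--147.

\bibitem[RWW]{RWW} O. Randal-Williams and N. Wahl, \emph{Homological stability for automorphism groups}, Adv. Math. \textbf{318} (2017), 534--626.

\bibitem[Sz]{Sz} M. Szymik, \emph{Homological stability fails for the Cremona groups, yet their stable homology is non-trivial}, arXiv:2403.07546.

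\bibitem[SW]{SW} M. Szymik and N. Wahl, \emph{The homology of the Higman--Thompson groups}, Invent. Math. \textbf{216} (2019), 445--518.

\bibitem[Z1]{Z1} I. Zakharevich, \emph{The K-theory of assemblers}, Adv. Math. \textbf{304} (2017), 1176--1218.

\bibitem[Z2]{Z2} I. Zakharevich, \emph{The annihilator of the Lefschetz motive}, Duke Math. J. \textbf{166} (2017), 1989--2022.

\end{thebibliography}

\end{document}
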